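\documentclass[leqno,12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
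\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}

\title[Projective realization]
{Projective realization of automorphism groups in Fujiki's class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact complex space in Fujiki's class $\mathcal{C}$, for instance a compact K\"ahler manifold.
We prove that $\Aut(X)$ embeds, as an abstract group, into the automorphism group of a complex projective manifold.
The proof goes through a structure theorem for group actions without invariant subvarieties, which uses the recent abundance theorem for K\"ahler manifolds.

We give two applications.
Every finitely generated subgroup of $\Aut(X)$ is residually finite and virtually torsion-free.
This extends a theorem of Bass and Lubotzky from the algebraic case.
When $X$ is smooth, every finitely generated subgroup of $\Aut(X)/\Aut_0(X)$ is linear over $\ZZ$.
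\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a reduced compact complex space in \emph{Fujiki's class $\mathcal{C}$},
so that each irreducible component of $X$ is bimeromorphic to a compact K\"ahler manifold.
We write $\Aut(X)$ for its group of biholomorphic automorphisms and $\Aut_0(X)$ for the identity component.
Background on these groups can be found in \cite{Fuj78} and \cite{Lie78}.

Does every group acting faithfully on $X$ also act faithfully on a projective manifold?
This is a version of the Kodaira problem for groups.
It matters because several basic theorems on automorphisms of projective varieties are proved by reduction modulo $p$, which has no meaning on $X$; see Cantat's list \cite{Can18} for this circle of problems.
One cannot deform $X$ together with its automorphisms to a projective manifold, as the examples of McMullen \cite{McM02} and Voisin \cite{Voi04} show.
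Nor is it enough to know the kernel and the image of the representation on $H^2(X,\ZZ)$, since the difficulty lies in the extension of one by the other.
Our approach is to restrict the action to a smallest invariant subvariety.
There every equivariant coherent sheaf is locally free, and this is rigid enough to confine the non-algebraic part of the action to complex tori.

We answer the question as follows.

\begin{theorem}\label{main-thm}
Let $X$ be a reduced compact complex space in Fujiki's class $\mathcal{C}$.
Then there exist a complex projective manifold $V$ and an injective group homomorphism
\[
\Aut(X)\hookrightarrow \Aut(V).
\]
\end{theorem}

\begin{remark}
(1) The embedding cannot be holomorphic in general, as one sees by taking for $X$ a non-algebraic torus.

(2) The proof uses numerical abundance for compact K\"ahler manifolds (Theorem~\ref{thm-abundance}).
In arbitrary dimension this is a result of the recent preprint \cite{OAI26}, which builds on companion preprints.
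We quote it without proof and apply it only once, in Proposition~\ref{prop-c1}.
If $\Aut(X)$ preserves a non-empty analytic subset of dimension at most $3$ in a manifold $X$, then abundance for threefolds (\cite{CHP16}, \cite{DO24}) suffices.
\end{remark}

By theorems of Malcev and Selberg, a finitely generated subgroup of $\GL_n(\CC)$ is residually finite and has a torsion-free subgroup of finite index.
Bass and Lubotzky \cite{BL83} proved the same for finitely generated groups of automorphisms of complex algebraic varieties.
Other properties of linear groups have been carried over to the non-algebraic setting, such as the Tits alternative for K\"ahler manifolds \cite{CWZ14} and the Jordan property in class $\mathcal{C}$ \cite{MPZ22}.
To our knowledge, the properties of Malcev and Selberg remained open, even for K\"ahler manifolds with discrete automorphism group.

\begin{corollary}\label{main-cor-BL}
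Let $X$ be a reduced compact complex space in Fujiki's class $\mathcal{C}$.
Then every finitely generated subgroup of $\Aut(X)$ is residually finite and virtually torsion-free.
\end{corollary}

Suppose now that $X$ is smooth.
Then $\Aut(X)/\Aut_0(X)$ is an extension of a subgroup of some $\GL_n(\ZZ)$ by a finite group.
This is due to Lieberman \cite{Lie78} and Fujiki \cite{Fuj78} in the K\"ahler case, and to Jia and Meng \cite[Corollary~1.3]{JM22} in class $\mathcal{C}$.
Such extensions need not be linear.
Indeed, Deligne \cite{Del78} showed that the preimage of $\mathrm{Sp}_{2g}(\ZZ)$ in the connected triple cover of $\mathrm{Sp}_{2g}(\RR)$ is not residually finite for $g\geq 2$.
Our second corollary excludes examples of this kind.

\begin{corollary}\label{main-cor-components}
Let $X$ be a compact complex manifold in Fujiki's class $\mathcal{C}$.
Then $\Aut(X)/\Aut_0(X)$ embeds into the automorphism group of a projective manifold,
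and each of its finitely generated subgroups embeds into some $\GL_n(\ZZ)$.
\end{corollary}

Meng, Perroni and Zhang \cite{MPZ22} already studied $\Aut(X)$ through an invariant submanifold and its normal bundle, which is enough to see finite subgroups.
We need all subgroups, so we use jet bundles and describe the invariant submanifold itself (Theorem~\ref{thm-structure}).
For a cyclic group, an action without invariant subvarieties is generated by a \emph{wild automorphism} in the sense of \cite{RRZ06}, and the first steps of our description follow \cite{OZ22}.

\section{Preliminaries}

Complex spaces are reduced, manifolds are connected, and analytic subsets are closed.
Groups are abstract groups acting by biholomorphisms, not necessarily faithfully.
A \emph{$G$-sheaf} is a coherent sheaf with a $G$-linearization.
For a vector bundle $E$ on $Y$, let $\Aut(Y,E)$ be the group of bundle automorphisms of $E$ covering some automorphism of $Y$.

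\begin{definition}
A group is \emph{realizable} if it is isomorphic to a subgroup of $\Aut(V)$ for some complex projective manifold $V$.
\end{definition}

\begin{lemma}\label{lem-closure}
Realizability passes to subgroups, finite products, overgroups of finite index, and quotients by finite normal subgroups.
If $E$ is a vector bundle on a projective manifold $V$, then $\Aut(V,E)$ is realizable.
In particular, so is $\GL_n(\CC)$.
\end{lemma}

\begin{proof}
Subgroups and products are clear.
Let $H\leq\Aut(V)$ with $\dim V>0$.
A group containing $H$ with index $k$ embeds into $H\wr \mathfrak{S}_k\leq\Aut(V^k)$.
If $\Delta$ is a finite normal subgroup of $H$, then $H/\Delta$ acts faithfully on $V/\Delta$, hence on its equivariant resolution (cf.~\cite{BM97}).
Finally, $\Aut(V,E)$ acts faithfully on $\PP(E\oplus\OO_V)$.
\end{proof}

For tori we use a doubling construction, in the spirit of Zarhin's trick.

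\begin{lemma}\label{lem-double}
Let $M$ be a line bundle on a complex torus $T$.
There are a complex structure on $T\times T$ making it an abelian variety $A$, and a holomorphic structure $\mathcal{L}$ on the smooth line bundle $M\boxtimes M$, such that the diagonal actions define homomorphisms
\[
\Aut(T)\hookrightarrow\Aut(A)\quad\text{and}\quad \Aut(T,M)\to\Aut(A,\mathcal{L}).
\]
\end{lemma}

\begin{proof}
Write $T=\Lambda_{\RR}/\Lambda$.
The map $(u,v)\mapsto u\otimes 1+v\otimes i$ identifies $T\times T$ with
$A\coloneqq(\Lambda\otimes\CC)/(\Lambda\otimes\ZZ[i])$, which is a power of the elliptic curve $\CC/\ZZ[i]$.
Every automorphism of $T$ is affine, so it acts holomorphically on $A$.

The bundle $M$ has a Hermitian metric with translation invariant curvature $\theta$, unique up to a constant factor.
Its Chern connection is therefore preserved by $\Aut(T,M)$.
The induced connection on $M\boxtimes M$ has curvature $\theta(u,u')+\theta(v,v')$.
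This form is invariant under $(u,v)\mapsto(-v,u)$, so it has type $(1,1)$ on $A$.
Thus the connection defines a holomorphic structure $\mathcal{L}$, which is preserved by $g\boxtimes g$ for all $g\in\Aut(T,M)$.
\end{proof}

We denote by $\Aut_\tau(X)$ the kernel of the action of $\Aut(X)$ on $H^2(X,\RR)$.
The next statement combines \cite[Corollary~1.3]{JM22} with Fujiki's compactness theorem \cite{Fuj82}.

\begin{theorem}\label{thm-finite}
Let $X$ be a compact complex manifold in class $\mathcal{C}$.
Then $\Aut_0(X)$ has finite index in $\Aut_\tau(X)$.
The graphs of the elements of $\Aut_\tau(X)$ lie in finitely many irreducible components of the Douady space of $X\times X$, and these components are compact.
\end{theorem}

We also need two results on canonical bundles.
The first is \cite[Theorem~1.1]{Ou25}.
The second is the case of zero boundary and zero nef part in \cite[Theorem~1.1]{OAI26}.

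\begin{theorem}\label{thm-ou}
A compact K\"ahler manifold which is not uniruled has pseudo-effective canonical bundle.
\end{theorem}

\begin{theorem}\label{thm-abundance}
Let $B$ be a compact K\"ahler manifold with $K_B$ nef.
Then $c_1(K_B)$ is the first Chern class of a semiample $\mathbb{Q}$-line bundle.
\end{theorem}

\section{Minimal actions}

This section describes the manifolds that occur as smallest invariant subvarieties.

\begin{definition}
An action of a group $G$ on a compact complex manifold $Y$ is \emph{minimal} if $\emptyset$ and $Y$ are the only $G$-invariant analytic subsets.
\end{definition}

\begin{lemma}\label{lem-minimal}
Let $G$ act minimally on $Y$.
\begin{enumerate}
\item Every subgroup of finite index acts minimally.
If each element of $G$ lifts to a finite \'etale Galois cover of $Y$, then the group of all lifts acts minimally on that cover.
\item Every $G$-sheaf on $Y$ is locally free.
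\item Let $f$ be an equivariant meromorphic map from $Y$ to a compact complex space.
Then $f$ is a holomorphic submersion onto a manifold $f(Y)$, on which $G$ acts minimally.
If $Y$ is K\"ahler, then so is $f(Y)$.
The higher direct images on $f(Y)$ of a $G$-sheaf commute with base change.
\item For $y_1,\dots,y_k\in Y$ and an analytic subset $D\neq Y$, there exists $g\in G$ with $g(y_j)\notin D$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Finite unions and finite images of nowhere dense analytic subsets are nowhere dense and analytic.

(2) The locus where the sheaf is not locally free is a proper invariant analytic subset.

(3) The indeterminacy locus, the preimage of the singular locus of $f(Y)$, and the critical locus are empty for the same reason.
Minimality on $f(Y)$ follows by taking preimages.
If $\omega$ is a K\"ahler form and $d$ is the relative dimension, then $f_*(\omega^{d+1})$ is a K\"ahler form.
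The dimensions of the fibrewise cohomology groups of a $G$-sheaf are invariant and Zariski upper semicontinuous.
So they are constant, and Grauert's base change theorem applies.

(4) Suppose not.
Then the Zariski closure of the orbit of $(y_1,\dots,y_k)$ in $Y^k$ lies in $\bigcup_j\pr_j^{-1}(D)$.
An irreducible component $O$ of this closure satisfies $\pr_j(O)\subseteq D$ for some $j$.
But $\pr_j(O)$ is invariant under a subgroup of finite index, contradicting (1).
\end{proof}

The next result is an analytic relative of the Chevalley--Kleiman projectivity criterion \cite{Kle66}.
Translates of a K\"ahler current by automorphisms are also used in \cite{JM22}, there within a fixed class.

\begin{proposition}\label{prop-kahler}
A compact complex manifold $Y$ in class $\mathcal{C}$ with a minimal action is K\"ahler.
\end{proposition}

\begin{proof}
Suppose not.
By \cite{HL83}, there is a non-zero positive current $R$ of bidimension $(1,1)$ which vanishes on all closed real $(1,1)$-forms.
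In particular, $R$ is $dd^c$-closed.

If $R'$ is a positive $dd^c$-closed current of bidimension $(1,1)$ and $Z$ is an analytic subset, then $dd^c(\mathbf{1}_ZR')$ is a positive measure (cf.~\cite{Bas94}, \cite{DEE03}).
Its total mass is zero, so $\mathbf{1}_ZR'$ is $dd^c$-closed.
We split off in this way the parts of $R$ carried by irreducible analytic subsets, in order of increasing dimension.
This gives an at most countable decomposition $R=\sum_{j\geq 1}R_j$.
Each $R_j$ is non-zero, positive and $dd^c$-closed.
It is carried by an irreducible analytic set $Z_j$ and has no mass on proper analytic subsets of $Z_j$.

The classes $[R_j]$ lie in the finite-dimensional space $H^{1,1}_{BC}(Y,\RR)^*$ and have sum zero.
A linear form which is non-negative on all of them must vanish on all of them.
So the convex cone they generate is a linear subspace, and there is a finite relation
\begin{equation}\label{eq-relation}
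\sum_{j=1}^k a_j[R_j]=0,\qquad a_j\geq 0,\quad a_1>0.
\end{equation}

By \cite[Theorems~0.7 and 3.2]{DP04}, there is a K\"ahler current $\theta+dd^c\varphi\geq\omega$, where $\theta$ is smooth and closed, $\omega$ is a Hermitian metric, and $\varphi$ is smooth outside an analytic subset $D\neq Y$ and tends to $-\infty$ along $D$.
After pulling back by an element of $G$, we may assume by Lemma~\ref{lem-minimal}(4) that $D$ contains none of $Z_1,\dots,Z_k$.
Then $R_1,\dots,R_k$ have no mass on $D$.

Let $\chi$ be a smooth convex function with $\chi(s)=s$ for $s\geq 0$ and $\chi$ constant for $s\leq -1$.
The smooth form $\theta+dd^c\chi(\varphi+t)$ is at least $\omega$ on $\{\varphi>-t\}$.
It is at least $-C\omega$ everywhere, with $C$ independent of $t$.
Pairing it with $R_j$ and letting $t\to\infty$, we get $R_j(\theta)\geq R_j(\omega)>0$ for $j\leq k$.
This contradicts \eqref{eq-relation}.
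\end{proof}

\begin{proposition}\label{prop-c1}
Let $G$ act minimally on a compact K\"ahler manifold $B$ which is not uniruled.
Then $c_1(B)=0$ in $H^2(B,\RR)$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm-ou}, $c_1(K_B)$ contains a positive current with minimal singularities.
Its Lelong numbers are $G$-invariant, and their positive upper level sets are proper analytic subsets by Siu's theorem.
So all its Lelong numbers vanish, and $K_B$ is nef (cf.~\cite{Dem92}).

Theorem~\ref{thm-abundance} gives a morphism $\phi\colon B\to N$ with connected fibres onto a normal projective variety, and an ample class $\eta$ on $N$, such that $c_1(K_B)=\phi^*\eta$.
The class $c_1(K_B)$ determines which subvarieties are contracted, so the action descends to $N$.
Hence $N$ is smooth and $\phi$ is a submersion.
Since $\eta$ is invariant, a subgroup of finite index acts on $N$ through the algebraic group $\Aut_0(N)$ (cf.~\cite{Lie78}).
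A closed orbit of this group must be all of $N$.
So $N$ is homogeneous.

The fibres of $\phi$ have torsion canonical bundle (cf.~\cite{Bea83a}).
By minimality, a single multiple $mK_{B/N}$ is trivial on all of them.
Then $mK_{B/N}=\phi^*\mathcal{H}$ with $\mathcal{H}=\phi_*(mK_{B/N})$.
The class $c_1(\mathcal{H})=m(\eta+c_1(N))$ is ample, because $-K_N$ is globally generated.
We equip $\mathcal{H}$ with the metric $\|s\|=(\int|s|^{2/m})^{m/2}$, where we integrate over the fibres.

Let $u\colon\CC\to N$ be holomorphic.
Choose a trivialization of $u^*\mathcal{H}$ and extract its $m$-th root on $B\times_N\CC$.
A component of the resulting \'etale cover is a smooth K\"ahler family over $\CC$ with trivial relative canonical bundle.
Its primitive middle cohomology is a real polarized variation of Hodge structure over $\CC$, hence is constant (cf.~\cite{GS69}).
So the Hodge metric on the line of holomorphic volume forms is flat, and therefore so is the metric on $u^*\mathcal{H}$.
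Every tangent vector of the homogeneous manifold $N$ is tangent to some $u$.
Thus the ample bundle $\mathcal{H}$ is flat, and $N$ is a point.
\end{proof}

We now come to the structure theorem.
The last step of its proof is a form of the theorem of Fujiki and Campana that algebraic fibres of an algebraic reduction are almost homogeneous (cf.~\cite{Fuj83}).

\begin{theorem}\label{thm-structure}
Let $G$ act minimally on a compact complex manifold $Y$ in class $\mathcal{C}$.
After replacing $Y$ with a finite \'etale Galois cover and $G$ with the group of all lifts, there are equivariant submersions with connected fibres
\[
Y\xrightarrow{\ \pi\ }Z\xrightarrow{\ q\ }T\times P
\qquad\text{and}\qquad h\colon Z\to S
\]
with the following properties.
\begin{enumerate}
\item $T$ is a complex torus, $P$ is a simply connected projective manifold, and $G$ acts diagonally on $T\times P$.
\item The fibres of $q$ are rationally connected projective manifolds.
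\item $S$ is a projective manifold and $Z$ embeds equivariantly into $S\times T$.
The fibres of $h$ are cosets of a fixed subtorus $T_0\subseteq T$.
\item The fibres of $\pi$ are rational homogeneous manifolds, hence are Fano.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop-kahler}, $Y$ is K\"ahler.
We view the maximal rationally connected fibration as the meromorphic map to the cycle space which sends a general point to the fibre through it (cf.~\cite{Cam04}).
It is equivariant.
By Lemma~\ref{lem-minimal}, it is a submersion $Y\to B$ onto a K\"ahler manifold.
All holomorphic $2$-forms on $Y$ come from $B$, so $Y\to B$ is a projective morphism by \cite[Theorem~1.1]{CH24}.
All its fibres are rationally connected (cf.~\cite[IV.3.11]{Kol96}), and $B$ is not uniruled by \cite{GHS03}.

By Proposition~\ref{prop-c1} and \cite{Bea83a}, a finite \'etale cover of $B$ is a product $T\times P$.
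Here $P=\prod P_i$, and each $P_i$ is an irreducible symplectic manifold or a simply connected projective Calabi--Yau manifold.
We choose the cover to correspond to a characteristic subgroup of $\pi_1(B)$, so that all automorphisms lift.
After base change, we may assume $B=T\times P$.
Then $\Aut(B)=\Aut(T)\times\Aut(P)$, and a subgroup of finite index in $G$ acts on each $P_i$ (cf.~\cite{Bea83b}).

Suppose that some $P_i$ is not projective.
It is then symplectic, say of dimension $2n$.
By Oguiso \cite{Ogu08}, $\Aut(P_i)$ has a finitely generated free abelian subgroup of finite index.
So a non-trivial free abelian group of automorphisms acts minimally on $P_i$.
Let $f\neq\id$ belong to this group, and let $\lambda$ be its eigenvalue on $H^2(P_i,\OO)$.
The holomorphic Lefschetz number $\sum_{j=0}^n\lambda^{jk}$ of $f^k$ is non-zero for $k=1$ or for $k=n+1$.
For this $k$, the fixed locus of $f^k$ is non-empty, proper and invariant, a contradiction.
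This proves (1).

We view the algebraic reduction of $Y$ as a map to the cycle space in the same way.
It is then an equivariant submersion $Y\to S$ with connected fibres.
The manifold $S$ is K\"ahler and Moishezon, hence projective.
Let $Z$ be the image of $Y$ in $S\times T$.
As $P$ is projective, $Y\to P$ factors through $S$.
So $Y\to B$ factors through $Z$, which defines $\pi$, $q$ and $h$.
Each fibre $Z_b$ of $q$ is the image of the fibre $Y_b$, and (2) follows.
In particular, $Z_b$ is simply connected, so the submersion $Y_b\to Z_b$ has connected fibres.

Each fibre $Z_s$ of $h$ is a connected submanifold of $T$.
Consider the Gauss map from $Z$ to a Grassmannian of $\Lie T$, which sends a point to the tangent space of the fibre through it.
Its target is projective, so it is constant on each $Z_s$.
Hence $Z_s$ is a coset of a subtorus.
There are only countably many subtori, so this subtorus does not depend on $s$.
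This proves (3).

Since $\pi$ is projective, $Y$ embeds over $Z$ into the projectivization of a vector bundle, say of rank $e$.
Let $Y^\sharp\to Y$ be the pullback of its frame bundle.
A point of $Y^\sharp$ determines a pointed subvariety $(F,y)$ of $\PP^{e-1}$, where $F$ is a fibre of $\pi$.
So we get a $\GL_e$-equivariant holomorphic map
\[
Y^\sharp\to\operatorname{Hilb}(\PP^{e-1})\times\PP^{e-1}.
\]
Let $H$ be the Zariski closure of its image, which is irreducible.
By Rosenlicht's theorem \cite{Ros56}, finitely many invariant rational functions separate the orbits in a dense Zariski open subset of $H$.
They induce meromorphic functions on $Y$, which come from $S$ and so are constant on a general $F$.
Hence the pairs $(F,y)$ with $y\in F$ general are all projectively equivalent.
In other words, the stabilizer of $F$ in $\PGL_e$ has an open orbit in $F$.

It follows that $F$ is unirational and that the cokernel of $\pi^*\pi_*T_{Y/Z}\to T_{Y/Z}$ has rank zero.
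This cokernel is a $G$-sheaf, so it vanishes.
Thus all fibres of $\pi$ are homogeneous projective manifolds with $b_1=0$.
Now (4) follows from the Borel--Remmert theorem.
\end{proof}

\section{Equivariant bundles along tori}

Throughout this section, $G$ acts minimally on a manifold $Z$ with equivariant maps $q$ and $h$ as in Theorem~\ref{thm-structure}.
We show how to detect unipotent and scalar automorphisms of a $G$-sheaf on projective manifolds.

A vector bundle on a torus is \emph{unipotent} if it is an iterated extension of trivial line bundles.
Let $\widehat{T}_0=\Pic^0(T_0)$, and let $\mathcal{P}$ be the normalized Poincar\'e bundle on $T_0\times\widehat{T}_0$.
The Fourier--Mukai transform with kernel $\mathcal{P}$ is an equivalence of the bounded coherent derived categories; see \cite{Muk81}, and \cite{BBP07} for arbitrary complex tori.
Up to a shift, it matches unipotent bundles with modules of finite length supported at $0\in\widehat{T}_0$.

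\begin{proposition}\label{prop-split}
Let $\mathcal{V}$ be a $G$-sheaf on $Z$ and let $s\in S$.
Then every direct summand of $\mathcal{V}|_{Z_s}$ has the form $U\oplus U'$, where $U$ is unipotent and $H^i(Z_s,U')=0$ for all $i$.
\end{proposition}

\begin{proof}
The linear part of the action on $T$ makes $G$ act on $T_0$ and $\widehat{T}_0$ by group automorphisms.
Each $\xi\in\widehat{T}_0$ defines a line bundle $\mathcal{P}_\xi$ on each fibre $Z_s$.
The set
\[
\Sigma\coloneqq\{(s,\xi)\in S\times\widehat{T}_0\mid H^*(Z_s,\mathcal{V}\otimes\mathcal{P}_\xi)\neq 0\}
\]
is analytic and $G$-invariant.
The transform of a summand of $\mathcal{V}|_{Z_s}$ is supported in the fibre $\Sigma_s$.
If $0$ is isolated in $\Sigma_s$ or absent from it, then this transform is the direct sum of a complex supported at $0$ and a complex supported away from $0$.
The inverse transform gives the required decomposition.

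So assume that $\dim_0\Sigma_s>0$ for some $s$.
This is an invariant analytic condition on $s$, hence it holds for all $s$.
Then $\Sigma$ has an irreducible component $W$ with $S\times\{0\}\subseteq W$ and $d\coloneqq\dim W-\dim S>0$.
Passing to a subgroup of finite index, we may assume that $W$ is invariant.

\begin{claim}\label{claim}
After passing to a further subgroup of finite index, there is a non-constant equivariant map $\nu\colon C\to\widehat{T}_0$ with $S\times\nu(C)\subseteq W$, such that either
\begin{enumerate}
\item[(a)] $\nu$ is the inclusion of a subtorus, or
\item[(b)] $C$ is a smooth projective curve on which $G$ acts trivially.
\end{enumerate}
\end{claim}

The identity component of $\{\xi\mid W+\xi=W\}$ is an invariant subtorus.
If it is non-zero, we are in case (a).
Suppose that it is zero.
Then $\{w\in W\mid w+C'\subseteq W\}$ is a proper analytic subset of $W$ for each of the countably many non-zero subtori $C'$.
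So for very general $s$, each component of $W_s$ has dimension $d$ and finite stabilizer in $\widehat{T}_0$.
Such a component is projective and of general type, and its Gauss map is generically finite (cf.~\cite[Theorem~10.9]{Uen75} and \cite[\S4]{GH79}).

Let $\gamma$ be the fibrewise Gauss map from $W$ to the Grassmannian of $d$-planes in $\Lie\widehat{T}_0$.
Fix a K\"ahler form $\beta$ on this Grassmannian.
For a holomorphic $1$-form $\zeta$ on $\widehat{T}_0$ and very general $s$, put
\[
\|\zeta\|^2\coloneqq\int_{W_s}\sqrt{-1}\,\zeta\wedge\overline{\zeta}\wedge\gamma^*\beta^{d-1}.
\]
Computing on a smooth model of $W$ where $\gamma$ is holomorphic, we see that this number is independent of $s$ and depends only on the class of $\beta$.
As $G$ acts trivially on the cohomology of the Grassmannian, the seminorm is $G$-invariant.

The forms of seminorm zero are those vanishing on the smooth locus of $W_s$.
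Their common kernel is $\Lie A_1$, where $A_1$ is the subtorus generated by the differences of points lying on the same component of $W_s$.
So $A_1$ is independent of the very general $s$ and is $G$-invariant.
The action on $\Lie A_1$ preserves a lattice and a Hermitian norm, so it factors through a finite group.
We may assume that $G$ acts trivially on $A_1$.

The image of $W$ in $S\times(\widehat{T}_0/A_1)$ is irreducible of dimension $\dim S$ and contains $S\times\{0\}$.
Hence $W\subseteq S\times A_1$.
For each $\xi\in A_1$, the set $\{s\mid(s,\xi)\in W\}$ is analytic and invariant, so it is $\emptyset$ or $S$.
Thus $W=S\times W_s$.
The normalization of a curve in $W_s$ gives case (b), and the claim follows.

Let $\mu\colon Z\times T_0\to Z$ be the translation action.
Consider the bundle $\mu^*\mathcal{V}\otimes(\id\times\nu)^*\mathcal{P}$ on $Z\times T_0\times C$.
By Claim~\ref{claim}, it has non-zero cohomology on every fibre of the projection to $Z\times C$.
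So one of its higher direct images $\mathcal{F}$ on $Z\times C$ has rank $r>0$.
Restricting the line bundle $(\bigwedge^r\mathcal{F})^{**}$ to the slices $\{z\}\times C$, we obtain a holomorphic map
\[
\delta\colon Z\to\Pic(C).
\]
It is equivariant, because $g^*\mathcal{F}\cong\mathcal{F}$ for all $g\in G$.
For $t\in T_0$, put $\mathcal{P}^t\coloneqq\mathcal{P}|_{\{t\}\times\widehat{T}_0}$.
By the bilinearity of $\mathcal{P}$, the pullback of $\mathcal{F}$ by the translation $z\mapsto z+t$ is $\mathcal{F}\otimes\pr_C^*\nu^*(\mathcal{P}^t)^{-1}$.
Therefore
\begin{equation}\label{eq-delta}
\delta(z+t)=\delta(z)\otimes\nu^*(\mathcal{P}^t)^{-r}.
\end{equation}

In case (b), $\delta$ is $G$-invariant, and it is non-constant by \eqref{eq-delta}.
Its fibres contradict minimality.
In case (a), \eqref{eq-delta} shows that $\delta$ maps $Z$ onto a connected component of $\Pic(C)$.
The symmetric line bundles in this component form a non-empty finite invariant set.
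Its preimage again contradicts minimality.
\end{proof}

Let $\mathcal{A}_k$ be the sheaf of functions on $T$ which, in local linear coordinates $z$, are polynomials of degree at most $k$ in $\overline{z}$ with holomorphic coefficients.
These may be viewed as fibrewise polynomial functions on the universal vector extension of $T$.
The sheaf $\mathcal{A}_k$ is a locally free $\OO_T$-module.
It is an $\Aut(T)$-sheaf, since automorphisms of $T$ are affine.

\begin{lemma}\label{lem-unipotent}
A unipotent bundle $U$ of rank $r\leq k$ on a coset $T'$ of $T_0$ is a subsheaf of $(\mathcal{A}_k|_{T'})^{\oplus r}$.
\end{lemma}

\begin{proof}
Near $0\in\widehat{T}_0$, the bundle $\mathcal{P}$ is the trivial smooth line bundle with the operator $\overline{\partial}+\sum w_j\,d\overline{z}_j$, for suitable coordinates $w_j$ on $\widehat{T}_0$.
As $U$ is the transform of a module of finite length, it is the trivial smooth bundle with an operator $\overline{\partial}+\sum N_j\,d\overline{z}_j$, where the $N_j$ are commuting nilpotent matrices.
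Its local holomorphic sections are the functions $\exp(-\sum N_j\overline{z}_j)f(z)$ with $f$ holomorphic.
Their $r$ components are sections of the analogue $\mathcal{A}_k'$ of $\mathcal{A}_k$ on $T'$.
Finally, a linear projection $\Lie T\to\Lie T_0$ retracts a neighbourhood of $T'$ onto $T'$.
Pullback by this retraction embeds $\mathcal{A}'_k$ into $\mathcal{A}_k|_{T'}$.
\end{proof}

\begin{proposition}\label{prop-unipotent}
Let $E$ be a vector bundle on $Z$, and let $\mathfrak{n}$ be the nilradical of the centre of $\End(E)$.
Suppose that $1+\mathfrak{n}\leq G\leq\Aut(Z,E)$.
Then there is a $G$-sheaf on $S$ on which $1+\mathfrak{n}$ acts faithfully.
\end{proposition}

\begin{proof}
We have $1+\mathfrak{n}=\exp\mathfrak{n}$.
Let $\mathfrak{k}\subseteq\mathfrak{n}$ be a non-zero $G$-stable linear subspace.
We construct a $G$-sheaf $\mathcal{W}$ on $S$ such that the elements $x\in\mathfrak{k}$ with $\exp x$ trivial on $\mathcal{W}$ form a proper linear subspace of $\mathfrak{k}$.
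This subspace is again $G$-stable, so the result follows by iterating and taking a direct sum.

Among the $G$-equivariant subquotients of $E$ on which $\mathfrak{k}$ acts non-trivially, choose $E'$ of least rank.
Put $E''\coloneqq\mathfrak{k}E'$.
By nilpotence $E''\neq E'$, so $\rk E''<\rk E'$ by Lemma~\ref{lem-minimal}(2).
Hence $\mathfrak{k}E''=0$.
The action on $E'$ is thus given by a non-zero linear map
\[
\sigma\colon\mathfrak{k}\to H^0(Z,\mathcal{V}),\qquad \mathcal{V}\coloneqq\sHom(E'/E'',E'').
\]
Let $\widetilde{\mathcal{V}}\subseteq\sHom(E'/E'',E')$ be the preimage of $\OO_Z\cdot\id\subseteq\sEnd(E'/E'')$.
There is an exact sequence of $G$-sheaves
\[
0\longrightarrow\mathcal{V}\longrightarrow\widetilde{\mathcal{V}}\xrightarrow{\ \epsilon\ }\OO_Z\longrightarrow 0,
\]
and $\exp x$ acts on $\widetilde{\mathcal{V}}$ by $v\mapsto v+\epsilon(v)\sigma(x)$ for $x\in\mathfrak{k}$.
With $k=\rk\widetilde{\mathcal{V}}$, we set
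\[
\mathcal{W}\coloneqq h_*\sHom(\widetilde{\mathcal{V}},\pr_T^*\mathcal{A}_k).
\]

If $\sigma(x)=0$, then $\exp x$ is trivial on $\mathcal{W}$.
Otherwise, choose $s$ with $\sigma(x)|_{Z_s}\neq 0$, and write $\mathcal{V}|_{Z_s}=U\oplus U'$ as in Proposition~\ref{prop-split}.
Since $U'$ has no sections, $\sigma(x)$ has non-zero image in the unipotent bundle $\widetilde{\mathcal{V}}|_{Z_s}/U'$.
Lemma~\ref{lem-unipotent} provides $\psi\colon\widetilde{\mathcal{V}}|_{Z_s}\to\mathcal{A}_k|_{Z_s}$ with $\psi(\sigma(x))\neq 0$.
By base change, $\psi$ is a vector in the fibre of $\mathcal{W}$ at $s$.
It is not fixed by $\exp x$.
So the subspace in question is $\ker\sigma$.
\end{proof}

For scalars, we reduce to bundles which are semi-homogeneous in the sense of Mukai \cite{Muk78} along the torus, and then to line bundles.

\begin{proposition}\label{prop-scalar}
Let $E\neq 0$ be a vector bundle on $Z$, and suppose that $G\leq\Aut(Z,E)$ contains the scalars $\CC^*$.
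Then a subgroup of finite index in $G$ admits a homomorphism to a realizable group which is injective on $\CC^*$.
\end{proposition}

\begin{proof}
Every subgroup of finite index contains the divisible group $\CC^*$.
We say that an equivariant sheaf has \emph{weight one} if each $c\in\CC^*$ acts on it as multiplication by $c$.

\emph{Step 1. Descent to $T\times P$.}
Let $F$ be a fibre of $q$ and $d=\dim F$.
Since $\chi(F,\OO_F)=1$, some Chern number $c_{i_1}\cdots c_{i_l}$ of $F$ is non-zero.
The $K$-theory class $x_i=\gamma^i(T_F-d)$ is an integral combination of exterior powers of $T_F$.
Its Chern character is $c_i$ plus terms of higher degree.
By Riemann--Roch,
\[
\chi(F,E\otimes x_{i_1}\cdots x_{i_l})=\rk E\cdot c_{i_1}\cdots c_{i_l}\neq 0.
\]
So $R^iq_*(E\otimes\mathcal{T})\neq 0$ for some $i$ and some tensor product $\mathcal{T}$ of exterior powers of the relative tangent bundle of $q$.
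This is a $G$-sheaf of weight one on $T\times P$.

Among all non-zero sheaves of weight one on $T\times P$ which are equivariant for a subgroup of finite index, choose one of least rank $r$.
We rename it $E$, and we rename the subgroup $G$.
Let $p\colon T\times P\to P$ be the projection, and put $E_x\coloneqq E|_{T\times\{x\}}$.

\emph{Step 2. For each $x\in P$, we have $[r]^*E_x\cong N_x^{\oplus r}$ for a line bundle $N_x$.}
Here $[r]$ is multiplication by $r$ on $T$.
The algebra bundle $\mathcal{R}=p_*\sEnd(E)$ has fibres $\End(E_x)$.
The kernel $\mathcal{J}$ of its trace form is a $G$-subsheaf whose fibres are the Jacobson radicals, because maps of $G$-sheaves have constant rank.
The subsheaf $\mathcal{J}E\neq E$ has weight one, so it is zero.
Hence the fibres of $\mathcal{R}$ are semisimple.
Their primitive central idempotents form a finite \'etale cover of $P$, which is trivial.
The resulting summands of $E$ are preserved by a subgroup of finite index, so there is only one.
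Therefore $\End(E_x)$ is a matrix algebra.
So $E_x$ is a direct sum of copies of a simple bundle $E_0$, whose rank $r_0$ divides $r$.

The bundle $\sEnd_0(E_0)$ of traceless endomorphisms is a summand of $\sEnd(E_x)$ without sections.
We apply Proposition~\ref{prop-split} with $Z=T\times P$ and $h=p$.
A non-zero unipotent bundle has a section, so all the cohomology of $\sEnd_0(E_0)$ vanishes.
Since $\Omega_T^1$ is trivial, the vanishing of $H^1$ gives a holomorphic connection on $\PP(E_0)$.
The vanishing of $H^0$ shows that this connection is flat.

Let $\pi_1(T)\to\PGL_{r_0}(\CC)$ be its monodromy.
Matrices lifting elements of the image commute up to $r_0$-th roots of unity, as one sees by taking determinants.
So the $r_0$-th power of such a matrix commutes with all of them.
It then defines an endomorphism of $E_0$, and hence is scalar.
Thus $[r]^*\PP(E_0)$ is trivial, which proves Step 2.

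\emph{Step 3. Doubling.}
Let $\widetilde{E}$ be the pullback of $E$ by $[2r]\times\id$.
The lifts of the elements of $G$ to this cover form an extension $\widetilde{G}$ of $G$ by the finite deck group $\Delta$, and $\CC^*\times\Delta\leq\widetilde{G}$.
By Step 2, $\sEnd(\widetilde{E})$ is trivial on the fibres of $p$.
So it is the pullback of the Azumaya algebra $p_*\sEnd(\widetilde{E})$.
Let $Q\to P$ be the associated Severi--Brauer variety.
It is a simply connected projective manifold, and $\PP(\widetilde{E})=T\times Q$ with $\widetilde{G}$ acting diagonally.

The tautological line subbundle $L$ on $T\times Q$ has weight one.
As $\Pic(Q)$ is discrete, $L\cong L_T\boxtimes L_Q$.
Here $L_T\cong[2]^*N_x$, so $L_T\cong M^{\otimes 2}$ for some line bundle $M$.
Each $g\in\widetilde{G}$ acts on $L$ as $g_T\boxtimes g_Q$, with $g_T\in\Aut(T,L_T)$ and $g_Q\in\Aut(Q,L_Q)$ unique up to mutually inverse scalars.

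There are finitely many square roots of $L_T$, so a subgroup $\widetilde{G}'$ of finite index fixes the class of $M$.
For $g\in\widetilde{G}'$ we have $g_T=g_M^{\otimes 2}$, with $g_M\in\Aut(T,M)$ unique up to sign.
In the notation of Lemma~\ref{lem-double}, put
\[
\rho(g)\coloneqq(g_M\boxtimes g_M)\boxtimes g_Q\in\Aut(A\times Q,\mathcal{L}\boxtimes L_Q).
\]
This does not depend on the choices, so $\rho$ is a homomorphism.
It is the identity on scalars.
It is injective on $\CC^*\times\Delta'$, where $\Delta'=\Delta\cap\widetilde{G}'$, because $\Delta$ acts faithfully on $A$.
The induced map $\widetilde{G}'/\Delta'\to\rho(\widetilde{G}')/\rho(\Delta')$ is therefore injective on $\CC^*$.
Its target is realizable by Lemma~\ref{lem-closure}.
\end{proof}

\section{Projective realization}

We first treat minimal actions, and then deduce Theorem~\ref{main-thm}.
Lemma~\ref{lem-closure} will be used without further mention.

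\begin{theorem}\label{thm-minimal}
Let $E$ be a vector bundle on a compact complex manifold $Y$ in class $\mathcal{C}$.
If $G\leq\Aut(Y,E)$ acts minimally on $Y$, then $G$ is realizable.
\end{theorem}

\begin{proof}
The group $G$ is a quotient of its group of lifts to a finite \'etale cover by a finite normal subgroup.
So we may assume that $Y$ is as in Theorem~\ref{thm-structure}.
Let $L$ be a power of $K_{Y/Z}^{-1}$ such that $L$ is $\pi$-very ample and $E\otimes L$ is $\pi$-generated.
An element of $G$ acting trivially on $Z$ and on $\pi_*L\oplus\pi_*(E\otimes L)$ acts trivially on $Y$, on $L$ and on $E$.
So we may assume that $Y=Z$ and $E\neq 0$.

The primitive central idempotents of $\End(E)$ give a decomposition $E=\bigoplus E_j$.
A subgroup of finite index preserves each summand, and it embeds into the product of its images in the groups $\Aut(Z,E_j)$.
We may thus assume that the centre of $\End(E)$ is a local algebra $\CC\oplus\mathfrak{n}$.
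We may also enlarge $G$ so that it contains $\CC^*\times(1+\mathfrak{n})$.

Since $Z\subseteq S\times T$, the group $\CC^*\times(1+\mathfrak{n})$ is exactly the kernel of
\[
\rho_0\colon G\to\Aut(S)\times\Aut(T)\times\GL(\End(E)).
\]
The target is realizable by Lemma~\ref{lem-double}.
Proposition~\ref{prop-unipotent} gives a homomorphism $\rho_1$ to a realizable group which is injective on $1+\mathfrak{n}$.
We apply Proposition~\ref{prop-scalar} to the image of $G$ in $\Aut(Z,E/\mathfrak{n}E)$.
This gives a homomorphism $\rho_2$ from a subgroup of finite index to a realizable group, which is injective on $\CC^*$ and trivial on $1+\mathfrak{n}$.
Then $(\rho_0,\rho_1,\rho_2)$ is injective on that subgroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
The group $\Aut(X)$ acts faithfully on an equivariant resolution of $X$ (cf.~\cite{BM97}).
A subgroup of finite index preserves each connected component of this resolution.
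So we may assume that $X$ is a manifold.

By the descending chain condition, there is a non-empty $\Aut(X)$-invariant analytic subset which is minimal for inclusion.
Its singular locus is invariant, hence empty.
Let $Y$ be one of its connected components, and let $G$ be the stabilizer of $Y$.
Then $Y$ is in class $\mathcal{C}$, and $G$ has finite index in $\Aut(X)$ and acts minimally on $Y$.
Let $J^k$ be the bundle on $Y$ of $k$-jets of functions on $X$, with fibres $\OO_{X,y}/\mathfrak{m}_y^{k+1}$.
By Theorem~\ref{thm-minimal}, it is enough to show that
\[
G\to\GL(H^2(X,\RR))\times\Aut(Y,J^k)
\]
is injective for large $k$.

Let $\mathcal{D}$ be the union of the components of the Douady space given by Theorem~\ref{thm-finite}.
Fix $y\in Y$.
Let $\mathcal{D}_k\subseteq\mathcal{D}$ parametrize the subspaces of $X\times X$ which contain the $k$-th infinitesimal neighbourhood of $(y,y)$ in the diagonal.
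The $\mathcal{D}_k$ form a decreasing sequence of analytic subsets of a compact space.
So there is $k$ with $\mathcal{D}_k=\mathcal{D}_l$ for all $l\geq k$.
If $g$ lies in the kernel for this $k$, then its graph belongs to $\mathcal{D}_k$, hence to every $\mathcal{D}_l$.
Thus $g$ agrees with the identity to infinite order at $y$, and $g=\id$.
\end{proof}

\section{Finitely generated group actions}

It remains to deduce the two corollaries.
We recall the theorem of Bass and Lubotzky \cite{BL83} in the case that we need.

\begin{theorem}\label{thm-BL}
A finitely generated group of automorphisms of a complex algebraic variety is residually finite and virtually torsion-free.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{main-cor-BL}]
Automorphisms of a projective manifold are algebraic.
So the result follows from Theorems~\ref{main-thm} and \ref{thm-BL}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main-cor-components}]
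Let $n=\dim X$ and fix $m>\dim\Aut_0(X)$.
The diagonal action of $\Aut_0(X)$ on $X^m$ is meromorphic in the sense of Fujiki.
So each orbit is Zariski open in its closure, which is analytic.
Moreover, sending a general point to the closure of its orbit defines a meromorphic map from $X^m$ to its cycle space (cf.~\cite[\S\S2 and 4]{Fuj78} and \cite{Fuj82}).
The image $Q$ is a compact complex space in class $\mathcal{C}$.
Since $\Aut_0(X)$ is normal in $\Aut(X)$ and preserves its own orbits, $\Aut(X)/\Aut_0(X)$ acts on $Q$.

This action is faithful.
Indeed, suppose that $f\notin\Aut_0(X)$ acts trivially on $Q$.
Then $f$ preserves a general orbit, so a general point of $X^m$ is fixed by some element of $f\Aut_0(X)$.
But the analytic set
\[
\{(g,x)\in f\Aut_0(X)\times X^m\mid g(x)=x\}
\]
has dimension at most $\dim\Aut_0(X)+m(n-1)<mn$.
Its projection to $X^m$ has measure zero, a contradiction.
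Theorem~\ref{main-thm} applied to $Q$ now gives the first assertion.

Let $\Gamma\leq\Aut(X)/\Aut_0(X)$ be finitely generated.
By Theorem~\ref{thm-finite}, the kernel $K$ of its action on $H^2(X,\ZZ)/\mathrm{torsion}$ is finite.
By Theorem~\ref{thm-BL}, $\Gamma$ is residually finite, so $K$ injects into a finite quotient $\overline{\Gamma}$.
Then $\Gamma$ acts faithfully on the lattice $(H^2(X,\ZZ)/\mathrm{torsion})\oplus\ZZ[\overline{\Gamma}]$.
\end{proof}

\end{document}
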